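\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Mahler's problem for Laurent series]{A dimension formula in Mahler's problem for Laurent series}
\author{Claude}
\date{Autonomous unpublished manuscript}

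\begin{abstract}
We determine the Hausdorff dimension of the set of Laurent series over $\F_p$ with missing digits and a prescribed exponent of approximation, for all exponents in an interval starting at the Dirichlet exponent. In particular, the very well approximable elements of such a Cantor set have full dimension. We prove the formula for systems of linear forms of any size, over any finite field, whenever the differences of the digits generate the group of all digits.
\end{abstract}

\maketitle

{\footnotesize Math Subject Classification 2020: 11J61, 11J83, 11K55, 37A17}

\section{Mahler's problem: Introduction and main results}

For a real number $\xi$, let $w(\xi)$ be the supremum of those $w$ for which $|x\xi-y|\le |x|^{-w}$ has infinitely many integer solutions. In 1984 Mahler~\cite{Ma} asked how well the elements of the middle third Cantor set $\cC$ can be approximated by rationals. Weiss~\cite{We} showed that $w(\xi)=1$ almost everywhere on $\cC$, and Bugeaud~\cite{Bu} that every value $w\ge1$ occurs. Write $\dim$ for Hausdorff dimension and $\delta=\dim\cC$. Levesley, Salp and Velani~\cite{LSV} proved that the very well approximable elements of $\cC$, those with $w(\xi)>1$, form a set of dimension at least $\delta/2$, and suggested that the true value is $\delta$. Bugeaud and Durand~\cite{BD} made the precise conjecture
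\begin{equation}\label{eq:BD}
\dim\{\xi\in\cC: w(\xi)\ge w\}=\max\Big\{\delta+\frac{2}{w+1}-1,\ \frac{\delta}{w+1}\Big\}.
\end{equation}
For missing digit sets of large dimension, progress on these questions was made by Fourier analysis~\cite{Yu,CVY}. More recently Chen~\cite{Ch} and He and Liao~\cite{HL} derived dimension estimates on real self-similar sets from the equidistribution theorems of B\'enard, He and Zhang~\cite{BHZ1,BHZ2}.

We study the same questions in positive characteristic. Let $A=\F_q[t]$ and $K=\F_q((1/t))$, with $|t|=q$, and define $w(\xi)$ for $\xi\in K$ using solutions in $A$. Pedersen~\cite{Pe} proved analogues of the results of~\cite{LSV,Bu} for the series over $\F_3$ with coefficients in $\{0,2\}$. Approximation by truncations, as used there, leads only to the second term in \eqref{eq:BD}, and so to the bound $\delta/2$. We settle the problem of Levesley, Salp and Velani for Laurent series over $\F_p$, and prove \eqref{eq:BD} for these series on an interval of exponents.

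\begin{theorem}\label{thm:A}
Let $p$ be a prime, let $\cD\subset\F_p$ have at least two elements, and put
\[
\cC=\Big\{\sum_{j\ge1}a_jt^{-j}: a_j\in\cD\Big\},\qquad \delta=\dim\cC=\frac{\log\#\cD}{\log p}.
\]
There is $w_0>1$ such that
\[
\dim\{\xi\in\cC:w(\xi)\ge w\}=\dim\{\xi\in\cC:w(\xi)=w\}=\delta+\frac{2}{w+1}-1
\]
for $1\le w\le w_0$. In particular $\dim\{\xi\in\cC:w(\xi)>1\}=\delta$.
\end{theorem}

This is a special case of a result on systems of linear forms. For an $m\times n$ matrix $Y$ over $K$, let $w(Y)$ be the supremum of those $w$ for which
\[
\|Y\bx-\by\|\le\|\bx\|^{-w}
\]
has infinitely many solutions $\bx\in A^n\setminus\{0\}$, $\by\in A^m$. Here $\|\cdot\|$ is the maximum norm. Dirichlet's theorem gives $w(Y)\ge n/m$.

Fix a non-constant base $b\in A$ and put $\beta=|b|$. Let $\cA$ be the additive group of $m\times n$ matrices over $A$ with entries of degree less than $\deg b$. Every element of $\T=\{Y:\|Y\|<1\}$ has a unique expansion $Y=\sum_{j\ge1}Y_jb^{-j}$ with digits $Y_j\in\cA$, and addition is digitwise. Fix $\cD\subset\cA$ such that
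\begin{equation}\label{eq:gen}
\cD-\cD\ \text{ generates the group }\ \cA.
\end{equation}
Let $\cC$ be the set of $Y\in\T$ with all digits in $\cD$. Its dimension is $\delta=\log\#\cD/\log\beta$.

\begin{theorem}\label{thm:B}
Assume \eqref{eq:gen}. There is $w_0>n/m$ such that
\[
\dim\{Y\in\cC:w(Y)\ge w\}=\dim\{Y\in\cC:w(Y)=w\}=\delta-\frac{mw-n}{w+1}
\]
for $n/m\le w\le w_0$.
\end{theorem}

The codimension $(mw-n)/(w+1)$ is the one that Kristensen~\cite{Kr} found in the space of all matrices. No lower bound on $\delta$ is assumed. Condition \eqref{eq:gen} cannot be omitted. For example, if it fails for $q=p$, $b=t$, $n=1$ and $m\ge2$, then $\cC$ lies in a rational affine hyperplane and $w(Y)\ge1/(m-1)$ on $\cC$. We do not obtain an explicit value of $w_0$, and we do not prove \eqref{eq:BD} for large $w$.

The main step is the equidistribution of a random walk on a space of lattices, with an exponential rate. Such walks were brought into the subject by Simmons and Weiss~\cite{SW} and by Khalil and Luethi~\cite{KhL}. As in~\cite{BH1,BHZ1,BHZ2}, we show that the walk acquires almost full dimension and then apply a spectral gap. In those papers the dimension grows by projection theorems of Bourgain's type. These fail over $K$, which has closed subfields of intermediate dimension, such as $\F_q((t^{-2}))$. We replace them by an entropy argument that uses addition of digits.

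\section{Lattices and random walks}

\subsection{The space of lattices}

Unless indicated otherwise, constants depend only on $q,b,m,n$ and $\cD$. Put $d=m+n$, $\cO=\F_q[[1/t]]$, $G=\SL_d(K)$ and $X=G/\SL_d(A)$. We view the points of $X$ as lattices $gA^d$, and write $\m$ for the invariant probability measure. Let $G_0=\SL_d(\cO)$, and for $k\ge1$ let $G_k$ be the kernel of reduction modulo $b^{-k}$ on $G_0$. Then $[G_0:G_k]\le\beta^{d^2k}$. For $x\in X$ let $\lambda(x)$ be the least norm of a non-zero vector of $x$, and put
\[
\hgt(x)=1/\m(G_0x).
\]

We use two known facts. First, the $G_0$-orbits in $X$ correspond bijectively to the lattices $\diag(t^{e_1},\dots,t^{e_d})A^d$ with $e_1\ge\dots\ge e_d$ and $\sum e_i=0$, and such an orbit has measure $\asymp q^{-\sum_{i<j}(e_i-e_j)}$; see~\cite[Section~4.1]{AGP}. On it $\lambda=q^{e_d}$, and $\sum_{i<j}(e_i-e_j)=-de_d+\sum_{i<j<d}(e_i-e_j)$. Summation gives
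\begin{equation}\label{eq:cusp}
\int\hgt^{1/2}d\m<\infty,\qquad \m\{\lambda\le\epsilon\}\asymp\epsilon^d\quad(0<\epsilon\le1).
\end{equation}
Second, there is $c>0$ such that for all $k\ge0$, all $g\in G$ and all $G_k$-invariant $\varphi,\psi\in L^2(X)$ with $\int\varphi\,d\m=0$,
\begin{equation}\label{eq:mix}
\Big|\int\varphi(gx)\psi(x)\,d\m(x)\Big|\ll\beta^{d^2k}\|g\|^{-c}\|\varphi\|_2\|\psi\|_2.
\end{equation}
This combines the spectral gap of $L^2_0(X)$~\cite{BL} with the bound of Cowling, Haagerup and Howe~\cite{CHH} for $G_0$-finite vectors; see~\cite[Theorems~5.4 and~5.6]{GN} and~\cite[Section~2]{AGP}. The factor $\beta^{d^2k}$ bounds the dimension of the $G_0$-span of a $G_k$-invariant function. All our functions are real valued.

\subsection{Equidistribution of the digit walk}

Let $\mu$ be the measure on $\cC$ for which the digits are independent and uniform in $\cD$. Put
\[
a=\begin{pmatrix}b^n\,\mathrm{Id}_m&0\\0&b^{-m}\,\mathrm{Id}_n\end{pmatrix},\qquad
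u(Y)=\begin{pmatrix}\mathrm{Id}_m&Y\\0&\mathrm{Id}_n\end{pmatrix}.
\]
Then $au(Y)a^{-1}=u(b^dY)$, and for $k,\ell\ge0$
\begin{equation}\label{eq:conj}
a^{\pm\ell}G_{k+d\ell}\,a^{\mp\ell}\subset G_k.
\end{equation}
For $i\le j$ let $S_{i,j}=\sum_{l=1}^{d(j-i)}Y_{di+l}b^{-l}$, and let $\mu_{j-i}$ be its law under $\mu$. The walk starting at $x_0\in X$ is $x_j=a^ju(S_{0,j})x_0$. It satisfies
\[
x_j=a^{j-i}u(S_{i,j})x_i,\qquad \hgt(x_{j+1})\le\beta^{d^3}\hgt(x_j),
\]
the latter by \eqref{eq:conj}. Its transition operator is $P\varphi(x)=\int\varphi(au(s)x)\,d\mu_1(s)$. If $\varphi$ is $G_k$-invariant, then $P^\ell\varphi$ is $G_{k+d\ell}$-invariant.

\begin{theorem}\label{thm:equi}
Assume \eqref{eq:gen}. There are $\eta\in(0,1)$ and $N_0$ with the following property. If $N\ge N_0$, $k\le\eta N$ and $\log\hgt(x_0)\le\eta N$, then every $G_k$-invariant function $\varphi$ with $|\varphi|\le1$ satisfies
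\[
\Big|P^N\varphi(x_0)-\int\varphi\,d\m\Big|\le e^{-\eta N}.
\]
\end{theorem}

The counterpart for real vectors is~\cite[Theorem~1.3]{BHZ2}. In the proof, \eqref{eq:mix} enters through two standard consequences. The second one is Margulis' thickening argument; compare~\cite{KwL}.

\begin{lemma}\label{lem:mix}
There are $c_1,c_2\in(0,1)$ such that the following holds.
\begin{itemize}
\item[(i)] If $\varphi\in L^2(X)$ is $G_k$-invariant with mean zero, then
\[
\|P^\ell\varphi\|_2^2\ll\beta^{d^2k}e^{-c_1\ell}\|\varphi\|_2^2.
\]
\item[(ii)] Let $1\le k\le c_2\ell$ and $x\in X$. Let $f$ be the density with respect to $\m$ of $ga^\ell u(Y)x$, where $g\in G_k$ and $Y\in\T$ are independent and Haar distributed. Then $\|f\|_2^2\ll\hgt(x)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The left hand side is the mean of $\int\varphi(gx)\varphi(x)\,d\m(x)$ over $g=u(b^{d\ell}(S-S'))$, where $S,S'$ are independent with law $\mu_\ell$. With probability at least $1-2^{-\ell}$ they differ in one of the first $\ell$ digits, and then $\|g\|\ge\beta^\ell$. Apply \eqref{eq:mix}.

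(ii) Every element of the compact group $H=G_ku(\T)$ is uniquely of the form $gu(Y)$, with $Y\in\T$ and $g\in G_k$ block lower triangular. The Haar measure of $H$ is the product measure, and $a^\ell ga^{-\ell}\in G_k$ for these $g$. Therefore
\[
\|f\|_2^2=\int_\T f(a^\ell u(Y)x)\,dY=\frac1{\m(Hx)}\int_{Hx}f(a^\ell y)\,d\m(y).
\]
Since $\m(Hx)\ge\beta^{-d^2k}/\hgt(x)$, estimate \eqref{eq:mix} bounds the right hand side by
\[
1+O\big(\beta^{3d^2k/2-c\ell}\hgt(x)^{1/2}\|f\|_2\big).
\]
The claim follows if $c_2$ is small.
\end{proof}

\section{Entropy, general position and the main lemma}

\subsection{Entropy deficiency}

For a random variable $Z$ with finitely many values, $\KL(Z\|\pi)$ denotes the relative entropy of its law with respect to a discrete probability measure $\pi$. We write $\KL(Z\|\pi\mid Z')$ for the mean of this quantity over the conditional laws given $Z'$, where $\pi$ may depend on $Z'$. We use the chain rule and the data processing inequality freely. For fixed $\pi$ we have
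\begin{equation}\label{eq:info}
\KL(Z\|\pi\mid Z')=\KL(Z\|\pi)+I(Z;Z'),
\end{equation}
where $I$ is mutual information. In particular, further conditioning never decreases relative entropy. We also need the Gibbs inequality
\begin{equation}\label{eq:gibbs}
\E\,\psi(Z)\le\KL(Z\|\pi)+\log\int e^{\psi}\,d\pi.
\end{equation}

Let $x$ be a random point of $X$ with finitely many values, and $L$ an open subgroup of $G_0$. Regard $\m$ as a measure on the countable set of $L$-orbits, and define the \emph{deficiency}
\[
D(x;L)=\KL(Lx\|\m)\ge0.
\]
The conditional deficiency $D(x;L\mid Z)$ is defined in the same way. For $L'\subset L$ we have
\begin{equation}\label{eq:lip}
0\le D(x;L')-D(x;L)\le\log[L:L'].
\end{equation}
Together with \eqref{eq:cusp} and \eqref{eq:gibbs}, this gives
\begin{equation}\label{eq:height}
\tfrac12\,\E\log\hgt(x)-O(1)\le D(x;G_k)\le\E\log\hgt(x)+d^2k\log\beta.
\end{equation}
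If $L_1L_2$ is a group, then
\begin{equation}\label{eq:super}
D(x;L_1)+D(x;L_2)\le D(x;L_1\cap L_2)+D(x;L_1L_2).
\end{equation}
Indeed, let $f_L$ be the density of $gx$, with $g$ Haar distributed in $L$ and independent of $x$. The difference in \eqref{eq:lip} is the relative entropy of $f_{L'}$ with respect to $f_L$. Averaging over $L_2$ maps the pair $(f_{L_1\cap L_2},f_{L_1})$ to $(f_{L_2},f_{L_1L_2})$, so \eqref{eq:super} follows by data processing.

\subsection{Submodules in general position}

The next lemma is a version for $K$ of the non-concentration of self-similar measures near subvarieties proved in~\cite{BHZ2}.

\begin{lemma}\label{lem:poly}
Let $Q$ be a non-zero polynomial over $K$ in the entries of $r$ matrices of size $m\times n$. Then $\int|Q|^{-\epsilon}d\mu^{\otimes r}<\infty$ for some $\epsilon>0$.
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the space of polynomials of degree at most $\deg Q$, and $\mathcal I$ the subspace vanishing on $\cC^r$. The maps $Y\mapsto(Y+s)/b$ with $s\in\cD^r$ send $\cC^r$ into itself. They act injectively on $\mathcal I$, hence bijectively. The group they generate contains the translations by $b^j(s-s')$ for $j\in\mathbb Z$ and $s,s'\in\cD^r$. By \eqref{eq:gen} these generate a dense group of translations, so $\mathcal I=0$.

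Thus the supremum over $\cC^r$ is a norm on $\mathcal P$, equivalent to the norm given by the coefficients. Hence there is $l$ such that every element of $\mathcal P$ has constant absolute value, equal to this supremum, on at least one of the pieces of $\cC^r$ obtained by fixing $l$ digits. By equivalence of norms, its supremum on every piece is at least $c'$ times its supremum on $\cC^r$, for some $c'\in(0,1)$. Each piece is an affine copy of $\cC^r$, so we may iterate and get
\[
\mu^{\otimes r}\big\{|Q|<c'^{\,j}\sup\nolimits_{\cC^r}|Q|\big\}\le\big(1-(\#\cD)^{-rl}\big)^j\qquad(j\ge1).\qedhere
\]
\end{proof}

Let $W$ be the $\cO$-module of $d\times d$ matrices over $\cO$ of trace zero, modulo the scalar matrices of trace zero. It is free; let $\omega$ be its rank. Over an algebraic closure $\overline K$, the adjoint action of $\SL_d$ on $W\otimes\overline K$ is irreducible. To see this, note that a non-scalar matrix has a conjugate with a non-zero entry off the diagonal. The roots are distinct non-trivial characters of the diagonal torus, so an invariant space containing this matrix contains a matrix unit $E_{ij}$ with $i\ne j$. The conjugates of $E_{ij}$ span the matrices of trace zero.

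Let $F\subset F'\subset W$ be given by the lower left $n\times m$ block and by the block lower triangular matrices, respectively. Their ranks are $\gamma\omega$ and $(1-\gamma)\omega$, where $\gamma=mn/\omega\le1/2$. For $s\in\T$ put $F_s=\Ad(u(-s))F$ and $F'_s=\Ad(u(-s))F'$.

Call a real function $\Delta$ on the submodules of $W$ \emph{admissible} if
\[
\Delta(M)+\Delta(M')\le\Delta(M\cap M')+\Delta(M+M')
\]
always holds, and $0\le\Delta(M')-\Delta(M)\le\log[M:M']$ whenever $M'\subset M$. The following lemma has the role of the subcritical projection theorems of~\cite{BH1,BH2}. The martingale in its proof is modelled on Ar\i kan's polarization~\cite{Ar}.

\begin{lemma}\label{lem:cross}
For every $\epsilon>0$ there are $r\ge1$ and a non-zero polynomial $Q$ over $\cO$ such that, for every admissible $\Delta$ and every $\bs=(s_1,\dots,s_r)\in\T^r$,
\[
\frac1r\sum_{l=1}^r\Delta(F_{s_l})\le\gamma\Delta(W)+(1-\gamma)\Delta(0)+\epsilon\big(\Delta(0)-\Delta(W)\big)+\log\frac1{|Q(\bs)|}.
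\]
The same holds for $F'$, with $\gamma$ and $1-\gamma$ interchanged.
\end{lemma}

\begin{proof}
For a word $\zeta\in\{+,-\}^\nu$ and $\bg\in\SL_d(\overline K)^{2^\nu}$, define a subspace $V_\zeta(\bg)$ recursively by $V_\emptyset(g)=\Ad(g)(F\otimes\overline K)$ and
\[
V_{\zeta+}(\bg,\bg')=V_\zeta(\bg)+V_\zeta(\bg'),\qquad V_{\zeta-}(\bg,\bg')=V_\zeta(\bg)\cap V_\zeta(\bg').
\]
On a dense Zariski open set, $V_\zeta$ has a constant dimension $\omega_\zeta$ and is a morphism to a Grassmannian. We have $\omega_{\zeta+}+\omega_{\zeta-}=2\omega_\zeta$. If $\omega_{\zeta+}=\omega_\zeta$, then $V_\zeta$ is generically constant. Since $V_\zeta(g\bg)=\Ad(g)V_\zeta(\bg)$, its value is an invariant subspace, and so $\omega_\zeta\in\{0,\omega\}$. Thus, along a uniformly random word, $\omega_\zeta$ is a martingale in $[0,\omega]$ with mean $\gamma\omega$ which moves by at least $1$ at each step until it reaches $0$ or $\omega$. Its second moment shows that the proportion of words of length $\nu$ with $0<\omega_\zeta<\omega$ is at most $\omega^2/\nu$. Take $\nu\ge\omega^2/\epsilon$ and $r=2^\nu$.

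The block lower triangular group preserves $F\otimes\overline K$, and its left translates by the matrices $u(-s)$ cover a dense open subset of $\SL_d$. So the generic dimensions do not change when we restrict to $g_l=u(-s_l)$. For these arguments put $W_\zeta(\bs)=W\cap V_\zeta$. Then $W_\zeta(\bs)\cap W_\zeta(\bs')=W_{\zeta-}(\bs,\bs')$, and
\[
[W_{\zeta+}(\bs,\bs'):W_\zeta(\bs)+W_\zeta(\bs')]\le|Q_\zeta(\bs,\bs')|^{-1}
\]
for a non-zero polynomial $Q_\zeta$ over $\cO$. Indeed, over the field of rational functions we can choose a basis of $V_{\zeta+}$ whose vectors have entries in $\cO[\bs,\bs']$ and each lie in one of the two summands. Let $Q_\zeta$ be a non-zero maximal minor of this basis, multiplied by a non-zero polynomial over $\cO$ that vanishes wherever the construction fails to commute with specialization.

Admissibility now gives
\[
\Delta(W_\zeta(\bs))+\Delta(W_\zeta(\bs'))\le\Delta(W_{\zeta+}(\bs,\bs'))+\Delta(W_{\zeta-}(\bs,\bs'))-\log|Q_\zeta(\bs,\bs')|.
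\]
By induction on the length of the words, there is a non-zero $Q$ over $\cO$ with
\[
\sum_{l=1}^r\Delta(F_{s_l})\le\sum_{\zeta\in\{+,-\}^\nu}\Delta(W_\zeta(\bs))-\log|Q(\bs)|,
\]
and we may assume that the dimensions are generic where $Q\ne0$. There, $\Delta(W_\zeta(\bs))$ equals $(\omega_\zeta/\omega)\Delta(W)+(1-\omega_\zeta/\omega)\Delta(0)$ if $\omega_\zeta\in\{0,\omega\}$, and otherwise exceeds this by at most $\Delta(0)-\Delta(W)$. Averaging over $\zeta$ proves the claim for $F$. The proof for $F'$ is the same, and we multiply the two polynomials.
\end{proof}

\subsection{The main lemma}\label{sec:main}

To get exponential bounds from entropy, we condition the digits on an arbitrary event that is not exponentially rare. Let $N\to\infty$ along a sequence. For each $N$ let a starting point $x_0$ and an event $\mathcal E$, depending on the first $dN$ digits, be given with
\begin{equation}\label{eq:setting}
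\log\hgt(x_0)=o(N),\qquad R:=-\log\mu(\mathcal E)=o(N).
\end{equation}
\emph{In this subsection and in Lemma~\ref{lem:full} the digits have the law $\mu(\,\cdot\mid\mathcal E)$.} The terms $o(N)$ may depend on the sequence and on parameters that are fixed as $N\to\infty$, but they are uniform in all times and levels. The chain rule gives
\begin{equation}\label{eq:tilt}
\KL(S_{i,j}\|\mu_{j-i}\mid x_i)\le R\qquad(0\le i<j\le N).
\end{equation}

Let $1\le\kappa\le N$. The map $g\mapsto g-\mathrm{Id}$ identifies $G_\kappa/G_{2\kappa}$ with the additive group of matrices of trace zero over $b^{-\kappa}\cO/b^{-2\kappa}\cO$. So $G_\kappa$ maps onto $b^{-\kappa}W/b^{-2\kappa}W$. For a module $M$ between $b^{-2\kappa}W$ and $b^{-\kappa}W$, let $G(M)$ be its preimage. Sums and intersections of modules correspond to products and intersections of groups. For $\kappa\le k\le2\kappa$ put
\[
L_k=G(b^{-k}W),\qquad D_i(k)=D(x_i;L_k).
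\]
The next lemma is a discrete heat inequality for $D_i(k)$. It contains an additional loss of deficiency whenever the new position of the walk reveals the latest digits.

\begin{lemma}\label{lem:heat}
Let $0\le i<j\le N$, $h=d(j-i)$ and $\kappa+h\le k\le2\kappa-h$. Then
\[
D_j(k)+I(S_{i,j};G_\kappa x_j)\le\gamma D_i(k-h)+(1-2\gamma)D_i(k)+\gamma D_i(k+h)+o(N).
\]
\end{lemma}

\begin{proof}
Write $S=S_{i,j}$. Conjugation by $a$ rescales the two off-diagonal blocks and fixes the diagonal ones. Hence, for $g=a^{j-i}u(s)$ with $s\in\T$,
\[
g^{-1}L_kg=G(M_s),\qquad M_s=b^{h-k}F_s+b^{-k}F'_s+b^{-k-h}W.
\]
By \eqref{eq:info} and $L_k\subset G_\kappa$, the left hand side in the lemma is at most
\begin{equation}\label{eq:start}
D(x_j;L_k\mid S)=D(x_i;G(M_S)\mid S).
\end{equation}

Fix $\epsilon>0$ and take $r,Q$ from Lemma~\ref{lem:cross}. Let $\bS=(S_1,\dots,S_r)$ consist of copies of $S$ that are conditionally independent given $x_i$. By \eqref{eq:tilt} and \eqref{eq:info},
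\begin{equation}\label{eq:copies}
\KL(\bS\|\mu_{j-i}^{\otimes r})+I(\bS;x_i)\le rR.
\end{equation}
Let $D_\bs(M)$ be the deficiency for $G(M)$ of the law of $x_i$ given $\bS=\bs$. Since conditioning does not decrease deficiency, \eqref{eq:start} is at most $\E\,\frac1r\sum_lD_\bS(M_{S_l})$.

We apply \eqref{eq:super} to $M_s$ and $b^{-k}W$, as in the multislicing argument of~\cite{BH1}:
\[
D_\bs(M_s)\le D_\bs(b^{-k}F'_s+b^{-k-h}W)+D_\bs(b^{h-k}F_s+b^{-k}W)-D_\bs(b^{-k}W).
\]
For $k'=k$ and $k'=k-h$, the function $\Delta(M)=D_\bs(b^{-k'}M+b^{-k'-h}W)$ is admissible by \eqref{eq:lip} and \eqref{eq:super}, and $\Delta(0)-\Delta(W)\le\omega h\log\beta$. Lemma~\ref{lem:cross} therefore yields
\begin{multline}\label{eq:three}
\frac1r\sum_lD_\bs(M_{s_l})\le\gamma D_\bs(b^{h-k}W)+(1-2\gamma)D_\bs(b^{-k}W)+\gamma D_\bs(b^{-k-h}W)\\
+2\epsilon\omega h\log\beta+2\omega\chi(\bs),
\end{multline}
where $\chi(\bs)=\min\{-\log|Q(\bs)|,\,h\log\beta\}$. The truncation is allowed because all deficiencies in \eqref{eq:three} differ by at most $2\omega h\log\beta$.

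The function $\chi$ depends only on the first $h$ digits of its arguments. So its exponential moments under $\mu_{j-i}^{\otimes r}$ and $\mu^{\otimes r}$ agree, and Lemma~\ref{lem:poly}, \eqref{eq:gibbs} and \eqref{eq:copies} give $\E\chi(\bS)\ll_\epsilon R+1=o(N)$. Moreover $\E D_\bS(b^{-k'}W)\le D_i(k')+rR$ for every $k'$, by \eqref{eq:info} and \eqref{eq:copies}. Taking expectations in \eqref{eq:three} proves the claim with error $O(\epsilon N)+o(N)$, and $\epsilon$ was arbitrary.
\end{proof}

A maximum principle allows us to iterate this inequality.

\begin{corollary}\label{cor:iter}
Let $J$ be bounded, and let $0\le i_0<\dots<i_J\le N$ have gaps at most $\ell$, where $4d\ell\le\kappa\le N$. Then
\begin{equation}\label{eq:budget}
D(x_{i_J};G_\kappa)+\sum_{l=1}^JI(S_{i_{l-1},i_l};G_\kappa x_{i_l})\le D(x_{i_0};G_{2\kappa})+O\Big(\frac{\ell N^2}{\kappa^2}\Big)+o(N),
\end{equation}
where the implied constant does not depend on $J$. If $\kappa\le N$ and $\kappa/N$ is bounded away from zero, then
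\begin{equation}\label{eq:persist}
D(x_j;G_\kappa)\le D(x_i;G_{2\kappa})+o(N)\qquad(0\le i\le j\le N).
\end{equation}
Finally,
\begin{equation}\label{eq:tight}
\E\log\hgt(x_j)=o(N)\qquad(0\le j\le N).
\end{equation}
\end{corollary}

\begin{proof}
By \eqref{eq:height} there is a constant $C_0$ such that $0\le D_i(k)\le C_0N$ for large $N$. Put $k_0=\lfloor3\kappa/2\rfloor$, $\Lambda=100C_0N/\kappa^2$ and
\[
\Phi_i=\max_{\kappa\le k\le2\kappa}\big(D_i(k)-\Lambda(k-k_0)^2\big).
\]
Then $D(x_i;G_\kappa)\le\Phi_i\le D(x_i;G_{2\kappa})$, and every maximizing $k$ satisfies $|k-k_0|\le\kappa/10$. For $0<j-i\le\ell$ we may thus apply Lemma~\ref{lem:heat} at a maximizer for $\Phi_j$. Using $D_i(k')\le\Phi_i+\Lambda(k'-k_0)^2$ we obtain
\[
\Phi_j+I(S_{i,j};G_\kappa x_j)\le\Phi_i+2\gamma\Lambda d^2(j-i)^2+o(N).
\]
Summation gives \eqref{eq:budget}. For \eqref{eq:persist}, take $\ell=\lfloor\epsilon N\rfloor$ and let $\epsilon\to0$. Lastly, \eqref{eq:persist} with $i=0$ and $\kappa=\lfloor\epsilon N\rfloor$, combined with \eqref{eq:height}, gives $\E\log\hgt(x_j)\le O(\epsilon N)+o(N)$ for every $\epsilon>0$.
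\end{proof}

\section{Proof of Theorem~\ref{thm:equi}}

By \eqref{eq:budget}, at some time the walk reveals little about its latest digits. We show that adding many blocks of digits then has little effect on its entropy, while their sum is nearly uniform. This use of convolution is in the spirit of~\cite{KV,LMP}. The alternating chain below resembles the one in Tao's entropic Balog--Szemer\'edi--Gowers lemma~\cite{Ta}.

\begin{lemma}\label{lem:full}
For every $\epsilon>0$ there is $\theta\in(0,1)$ such that, for every sequence satisfying \eqref{eq:setting},
\[
D(x_j;G_{\lfloor\theta N\rfloor})\le\epsilon\theta N+o(N)\qquad(N/2\le j\le N).
\]
\end{lemma}

\begin{proof}
We choose a large integer $r$ and a small $\tau>0$ at the end; the constants implied by $O(\cdot)$ do not depend on them. Put
\[
\kappa=\lfloor\tau N\rfloor,\qquad\ell=\lfloor\tau^3N\rfloor,\qquad h=d\ell,\qquad J=\lfloor\tau^{-3}/2\rfloor.
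\]
For small $\tau$ we have $4h\le\kappa$. Apply \eqref{eq:budget} to the times $0,\ell,\dots,J\ell$. By \eqref{eq:height} its right hand side is $O(\tau N)+o(N)$. Hence there is $i$ with $i+\ell\le N/2$ such that $S=S_{i,i+\ell}$ satisfies
\[
I(S;G_\kappa x_{i+\ell})\le O(\tau\ell)+o(N).
\]

The finite group $\T_h=\T/b^{-h}\T\cong\cA^h$ acts through $u$ on the set of $G_h$-orbits. Put $z=G_hx_i$ and $y=u(S)z=G_ha^{-\ell}x_{i+\ell}$. By \eqref{eq:conj}, $y$ is a function of $G_\kappa x_{i+\ell}$. So \eqref{eq:info} and \eqref{eq:tilt} give
\begin{equation}\label{eq:both}
\KL(S\|\mu_\ell\mid z)+\KL(S\|\mu_\ell\mid y)\le O(\tau\ell)+o(N).
\end{equation}

We define a Markov chain $z_0,y_1,z_1,\dots,y_r,z_r$. Let $z_0$ have the law of $z$. Draw $S_l$ from the law of $S$ given $z=z_{l-1}$, and put $y_l=u(S_l)z_{l-1}$. Then draw $S'_l$ from the law of $S$ given $y=y_l$, and put $z_l=u(-S'_l)y_l$. Each $y_l$ has the law of $y$, and each $z_l$ has the law of $z$. Also
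\[
z_r=u(T)z_0,\qquad T=\sum_{l=1}^r(S_l-S'_l).
\]
By the chain rule and \eqref{eq:both},
\[
\KL\big((S_1,S'_1,\dots,S_r,S'_r)\,\big\|\,\mu_\ell^{\otimes2r}\mid z_0\big)\le O(r\tau\ell)+o(N).
\]
Under $\mu_\ell^{\otimes2r}$ the $h$ digits of $T$ are independent. Each is the position after $r$ steps of a random walk on $\cA$ whose step distribution has support $\cD-\cD$. By \eqref{eq:gen} this walk tends to the uniform distribution. So under $\mu_\ell^{\otimes 2r}$ every value of $T$ has probability at most $e^{\epsilon_rh}/\#\T_h$, where $\epsilon_r\to0$ as $r\to\infty$. If $\pi$ is the uniform measure on $\T_h$, it follows that
\[
\KL(T\|\pi\mid z_0)\le\Theta,\qquad\text{where }\ \Theta=O\big((r\tau+\epsilon_r)\ell\big)+o(N).
\]
Let $\Omega$ be the $\T_h$-orbit of $z$, and $\pi_\Omega$ the uniform measure on it. The points $z_0$ and $z_r$ lie in the same orbit, and $v\mapsto u(v)z_0$ maps $\pi$ to the uniform measure on that orbit. Since $z_r$ has the law of $z$, data processing gives
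\begin{equation}\label{eq:unif}
\KL(z\|\pi_\Omega\mid\Omega)\le\Theta.
\end{equation}

We now return to the walk. Put $\ell'=\lfloor\ell/2\rfloor$, $k=\lfloor c_2\ell'\rfloor$ and $S^*=S_{i,i+\ell'}$. By \eqref{eq:tilt} and \eqref{eq:unif},
\[
\KL\big((z,S^*)\|\pi_\Omega\otimes\mu_{\ell'}\mid\Omega\big)\le\Theta+R.
\]
As $k+d\ell'\le h$, the orbit $z^*=G_kx_{i+\ell'}$ is a function of $(z,S^*)$. Let $\pi^*_\Omega$ be the image of $\pi_\Omega\otimes\mu_{\ell'}$ under this function. It is the law of $G_ka^{\ell'}u(Y)x$, where $Y$ is Haar distributed in $\T$ and $x$ is any point with $G_hx\in\Omega$. By Lemma~\ref{lem:mix}(ii), its density $f_\Omega$ with respect to $\m$ satisfies $\|f_\Omega\|_2^2\ll\hgt(x_i)$. We apply \eqref{eq:gibbs} to $\log f_\Omega$ and then use \eqref{eq:tight}:
\begin{align*}
D(x_{i+\ell'};G_k)&\le\KL(z^*\|\pi_\Omega^*\mid\Omega)+\E\log f_\Omega(z^*)\\
&\le2(\Theta+R)+\E\log\|f_\Omega\|_2^2\le2\Theta+o(N).
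\end{align*}

Put $\theta=c_2\tau^3/5$, so that $2\lfloor\theta N\rfloor\le k$ for large $N$. By \eqref{eq:persist}, for $N/2\le j\le N$,
\[
D(x_j;G_{\lfloor\theta N\rfloor})\le O\big((r\tau+\epsilon_r)\theta N\big)+o(N).
\]
It remains to choose first $r$ large and then $\tau$ small in terms of $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equi}]
Suppose the theorem is false. Then, along a sequence $N\to\infty$, there are points $x_0$ and $G_k$-invariant functions $\varphi$ of mean zero with
\[
\log\hgt(x_0)=o(N),\qquad k=o(N),\qquad|\varphi|\le2,\qquad|P^N\varphi(x_0)|\ge e^{-o(N)}.
\]
Take $\theta$ from Lemma~\ref{lem:full} for $\epsilon=c_1/(8d)$, and put
\[
\ell=\lfloor\theta N/(2d)\rfloor,\qquad B=\{x\in X:|P^\ell\varphi(x)|>e^{-c_1\ell/4}\}.
\]
For large $N$ the set $B$ is $G_{\lfloor\theta N\rfloor}$-invariant. Lemma~\ref{lem:mix}(i) gives $\m(B)\le e^{-c_1\ell/2+o(N)}$. Let $\mathcal E$ be the event $x_{N-\ell}\in B$. Since
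\[
|P^N\varphi(x_0)|\le e^{-c_1\ell/4}+2\mu(\mathcal E),
\]
condition \eqref{eq:setting} holds. After conditioning on $\mathcal E$, the point $x_{N-\ell}$ lies in $B$, and hence
\[
D(x_{N-\ell};G_{\lfloor\theta N\rfloor})\ge-\log\m(B)\ge2\epsilon\theta N-o(N).
\]
This contradicts Lemma~\ref{lem:full}.
\end{proof}

\section{Proof of Theorems~\ref{thm:A} and~\ref{thm:B}}

\subsection{Short vectors along the walk}

From now on the digits again have the law $\mu$. For the walk starting at $x_0=A^d$ put
\[
\sigma(Y)=\limsup_{N\to\infty}\frac{-\log\lambda(x_N)}{N\log\beta}\ge0.
\]
Dani's correspondence takes the form
\begin{equation}\label{eq:dani}
\sigma(Y)=\frac{m\,w(Y)-n}{w(Y)+1},
\end{equation}
with the value $m$ if $w(Y)=\infty$. Indeed, $x_N$ lies in the $G_0$-orbit of the lattice $a^Nu(Y)A^d$, whose vectors are $(b^{nN}(Y\bx-\by),b^{-mN}\bx)$. Let $w>n/m$ and $\sigma=(mw-n)/(w+1)$. A solution of $\|Y\bx-\by\|\le\|\bx\|^{-w}$ gives a vector of norm $\ll\beta^{-\sigma N}$ when $\beta^{dN}\asymp\|\bx\|^{w+1}$. Conversely, a non-zero vector of norm at most $\beta^{-\sigma N}$ gives a solution. If this happens for infinitely many $N$, then either the solutions are infinite in number, or one of them has $Y\bx=\by$ and we take its multiples.

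A \emph{cylinder of generation $j$} is a subset of $\cC$ obtained by fixing the first $dj$ digits. It has measure $\beta^{-d\delta j}$ and diameter at most $\beta^{-dj}$. Distinct cylinders of generation $j$ are at distance at least $\beta^{-dj}$.

Put $\eta_1=\eta/(2d)$, and fix $\sigma_0$ with
\begin{equation}\label{eq:sigma0}
0<\sigma_0<\min\{1,\delta\},\qquad d\sigma_0\log\beta<\min\{\eta/4,\,c_1\eta_1\}.
\end{equation}
Let $0<\sigma\le\sigma_0$. For every fixed starting point and all large $N$, Theorem~\ref{thm:equi} and \eqref{eq:cusp} give
\begin{equation}\label{eq:count}
\mu\{\lambda(x_N)\le\beta^{-\sigma N}\}\asymp\beta^{-d\sigma N}.
\end{equation}
This will give the upper bound for the dimension. For the lower bound we show that the event in \eqref{eq:count} is well spread at all intermediate scales. We use an energy estimate; compare~\cite{PR}.

\begin{lemma}\label{lem:spread}
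Let $0<\sigma'<\sigma\le\sigma_0$ and $\rho=\beta^{d\sigma}$, and fix any starting point $x_0\in X$. For all large $N$ there is a non-empty union $E'$ of cylinders of generation $N$ such that $\lambda(x_N)\le\beta^{-\sigma'N}$ on $E'$, and
\[
\mu(U\mid E')\le\rho^j\mu(U)
\]
for every cylinder $U$ of generation $j\le N$.
\end{lemma}

\begin{proof}
Put $\rho_1=\beta^{d\sigma'}<\rho$, $B=\{\lambda\le\beta^{-\sigma'N}\}$ and $E=\{x_N\in B\}$. Both $\m(B)$ and $\mu(E)$ are $\asymp\rho_1^{-N}$. The variables
\[
Z_j=P^{N-j}1_B(x_j)/\mu(E)\qquad(0\le j\le N)
\]
form a martingale with mean $1$, so their variances $v_j$ are non-decreasing. On a cylinder $U$ of generation $j$ we have $Z_j=\mu(U\mid E)/\mu(U)$.

Let $\varphi=1_B-\m(B)$ and suppose that $\ell=N-j\le\eta_1N$. The function $(P^\ell\varphi)^2$ is $G_{d\ell}$-invariant and bounded by $1$, and we have $j\ge N/2$ and $d\ell\le\eta j$. Theorem~\ref{thm:equi} at time $j$ and Lemma~\ref{lem:mix}(i) give
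\[
v_j\ll\rho_1^{2N}\big(\|P^\ell\varphi\|_2^2+e^{-\eta N/2}\big)\ll\rho_1^Ne^{-c_1\ell}+\rho_1^{2N}e^{-\eta N/2}.
\]
By \eqref{eq:sigma0} the last term tends to zero, and so does the whole bound for $\ell=\lfloor\eta_1N\rfloor$. By monotonicity, $v_j=o(1)$ uniformly at all earlier times. As $\rho<e^{c_1}$, we conclude that
\[
\sum_{j=1}^N\rho^{-j}v_j\ll(\rho_1/\rho)^N\sum_{\ell\ge0}(\rho e^{-c_1})^\ell+o(1)=o(1).
\]

Call a cylinder of generation $1\le j\le N$ heavy if $Z_j>\rho^{j-1/2}$ on it. There we have $Z_j\ll_\rho\rho^{-j}(Z_j-1)^2$. So the union of the heavy cylinders has measure $\ll_\rho\sum_j\rho^{-j}v_j=o(1)$ under $\mu(\,\cdot\mid E)$. Let $E'$ be $E$ with this union removed. For large $N$ we have $\mu(E')\ge\rho^{-1/2}\mu(E)$. A cylinder of generation $j\ge1$ that meets $E'$ is not heavy, which gives the claim. The case $j=0$ is trivial.
\end{proof}

\subsection{The dimension formula}

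\begin{proof}[Proof of Theorem~\ref{thm:B}]
Take $x_0=A^d$. By \eqref{eq:dani} it suffices to show that the subsets $\{\sigma(Y)\ge\sigma\}$ and $\{\sigma(Y)=\sigma\}$ of $\cC$ have dimension $\delta-\sigma$ for $0\le\sigma<\sigma_0$.

Let $0<\sigma'<\sigma\le\sigma_0$. If $\sigma(Y)\ge\sigma$, then $\lambda(x_N)\le\beta^{-\sigma'N}$ for infinitely many $N$. By \eqref{eq:count}, this event consists of $O(\beta^{d(\delta-\sigma')N})$ cylinders of generation $N$. Covering by these cylinders and letting $\sigma'\to\sigma$ gives
\begin{equation}\label{eq:upper}
\dim\{Y\in\cC:\sigma(Y)\ge\sigma\}\le\delta-\sigma.
\end{equation}

Now let $0<\sigma<\sigma_0$ and $\rho=\beta^{d\sigma}$, and choose positive numbers $\sigma_1<\sigma_2<\cdots$ tending to $\sigma$. We construct a probability measure $\mu'$ in stages, beginning with mass $1$ on $\cC$. Suppose that before stage $l$ the mass has been distributed among cylinders of generation $i$. For each of these finitely many cylinders, apply Lemma~\ref{lem:spread} to the subsequent digits, with $\sigma'=\sigma_l$ and starting point $x_i$, using a common $N\ge l(i+1)$. Divide the mass of the cylinder among its subcylinders of generation $i+N$ according to $\mu(\,\cdot\mid E')$.

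The bounds in Lemma~\ref{lem:spread} multiply from stage to stage. Hence
\[
\mu'(U)\le\rho^j\mu(U)=\beta^{-d(\delta-\sigma)j}
\]
for every cylinder $U$ of any generation $j$. On the support of $\mu'$ we have $\lambda(x_{i+N})\le\beta^{-\sigma_lN}$ at stage $l$. Since $N/(i+N)\to1$, this gives $\sigma(Y)\ge\sigma$. By the mass distribution principle, $\{\sigma(Y)\ge\sigma\}$ has positive Hausdorff measure in dimension $\delta-\sigma$. For $\sigma=0$ the same holds with $\mu'=\mu$.

By \eqref{eq:upper}, the set $\{\sigma(Y)>\sigma\}$ is a countable union of sets of dimension less than $\delta-\sigma$. So $\{\sigma(Y)=\sigma\}$ also has positive Hausdorff measure in dimension $\delta-\sigma$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take $q=p$, $b=t$ and $m=n=1$ in Theorem~\ref{thm:B}. Condition \eqref{eq:gen} holds because every non-zero element generates the additive group $\F_p$. The last claim follows on letting $w$ decrease to $1$.
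\end{proof}

\end{document}
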